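# Optimal rates for coordinate and derivative-free methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizing a $d$-dimensional quadratic with condition number $\kappa$ to accuracy $\varepsilon$ takes
$$\Theta\big(\min\{d^2,\ d\sqrt\kappa\,\ln(1/\varepsilon)\}\big)$$
partial derivatives or function values. The lower bound holds for all adaptive randomized algorithms, even if they may take arbitrary exact linear measurements of the Hessian. For general smooth strongly convex functions with $\kappa\le(d/\ln d)^2$, the accelerated rate is optimal at every accuracy. We also prove that square-root importance sampling has optimal complexity unless a few coordinates dominate. Finally, we show that Euclidean bilinear games have complexity $\Theta(d\min\{d,1/\varepsilon\})$. The main tool is a volume-expanding transport of symmetric matrices that preserves everything the algorithm has seen.

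## 1. Introduction

Deng, Lan and Rangarajan [1] choose the stepsizes and sampling probabilities of a block method to minimize an upper bound on its error. The same program for smooth problems led to accelerated coordinate descent [2, 3] and square-root sampling [4, 5]. Behind this work lies a basic question: what is the best rate available to *any* algorithm that sees only a few numbers per step?

**Model.** Algorithms are adaptive, randomized and Borel measurable. They receive exact real answers, compute for free, and make at most $T$ queries on every input. They must succeed with probability at least $2/3$ on each admissible instance.

A *linear measurement* of a matrix $H$ is a number $\operatorname{tr}(M^\top H)$, with $M$ chosen by the algorithm. For
$$f(x)=\tfrac12x^\top Hx-b^\top x\tag{1}$$
with $b$ known, a value, a partial derivative or a directional derivative is one linear measurement.

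An *$\varepsilon$-solution* is a point with $f(\hat x)-f^*\le\varepsilon\Delta$, where a bound $\Delta\ge f(0)-f^*$ is given to the algorithm. Lower bounds for this criterion also apply to relative error. We write $\Lambda=\ln(1/\varepsilon)$. The letters $c,C$ denote positive absolute constants, and $\|\cdot\|$ is the operator norm.

### Previous results

- Lee and Sidford [3] proved a lower bound for accelerated coordinate descent under a span assumption, with random coordinates. They left open whether the assumption is necessary.
- Dorn et al. [7] proved that $\Omega(d\min\{d,\sqrt\kappa\})$ exact values are needed by randomized algorithms. This improved a deterministic bound of Wu et al. [8]. For non-quadratic functions and fixed $\kappa$, they also proved $\Omega_\kappa(d\Lambda)$. The upper bound is $O(d\sqrt\kappa\,\Lambda)$ [6, 8]. Both [7] and [8] leave the joint dependence on $\kappa$ and $\varepsilon$ open.
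- For bilinear games on Euclidean unit balls, [7] proved $\Omega(d\min\{d,\varepsilon^{-1/2}\})$.
- For full matrix–vector products, the deterministic bound is classical [10]. Randomized bounds include $\Omega(\sqrt\kappa/\operatorname{polylog}\kappa)$ [11] and, in unrestricted dimension, $\Omega(\sqrt\kappa\,\Lambda)$ [12, 13]. See also [14]. Such bounds do not supply the factor $d$ for scalar queries.

### New results

**Theorem 1 (quadratics).** Let $d\ge2$, $\kappa\ge2$ and $0<\varepsilon\le1/25$. Suppose $b$ is known and $I\preceq H\preceq\kappa I$. The number of linear measurements needed to find an $\varepsilon$-solution of (1) is
$$\Theta\big(\min\{d^2,\ d\sqrt\kappa\,\Lambda\}\big).$$

The upper bound comes from conjugate gradients or from reading $H$. It can be attained with partial derivatives alone or with values alone.

If the variables form $n$ equal blocks, it follows that $\Theta(n\min\{d,\sqrt\kappa\,\Lambda\})$ block gradients are necessary and sufficient. The case $n=1$ is the matrix–vector model, for which we claim no priority.

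**Theorem 2 (importance sampling).** Let $d\ge2$, $L_1\ge\dots\ge L_d\ge2$ and $0<\varepsilon\le1/25$. Consider (1) with $H\succeq I$ and $H_{ii}\le L_i$. Achieving $f(\hat x)-f^*\le\varepsilon(f(0)-f^*)$ requires at least
$$c\sum_{i=1}^d\min\{i,\ \sqrt{L_i}\,\Lambda\}$$
partial derivatives.

This sum is at least $\Lambda\sum_i\sqrt{L_i}-\Lambda^2L_1$. Hence the bound $O(\Lambda\sum_i\sqrt{L_i})$ of [4], obtained by sampling coordinate $i$ with probability proportional to $\sqrt{L_i}$, is optimal for every profile with $\sum_i\sqrt{L_i}\ge2\Lambda L_1$.

**Theorem 3 (every accuracy).** Let $d\ge2000$, $\kappa\ge20$ and $0<\varepsilon\le1/25$. Suppose each query returns a value and one directional derivative. Finding an $\varepsilon$-solution of a $1$-strongly convex, $\kappa$-smooth function requires at least
$$c\,d\min\{\sqrt\kappa,\ d/\ln d\}\,\Lambda$$
queries. For $\kappa\le(d/\ln d)^2$ the complexity is therefore $\Theta(d\sqrt\kappa\,\Lambda)$, however small $\varepsilon$ is.

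**Theorem 4 (bilinear games).** Let $d\ge C$ and $0<\varepsilon\le c$. Suppose $b$ is known and $G\in\mathbb R^{d\times d}$ has $\|G\|\le1$. Finding a feasible $x$ with additive error $\varepsilon$ for
$$\min_{|x|\le1}|Gx-b|=\min_{|x|\le1}\max_{|y|\le1}y^\top(Gx-b)$$
takes $\Theta(d\min\{d,1/\varepsilon\})$ linear measurements of $G$.

Here the upper bound comes from mirror-prox [15] or from reading $G$.

### Idea of the proof

Suppose an algorithm has solved $Hx=b$ very accurately and measured its residual. Then every singular matrix consistent with its answers has a kernel almost orthogonal to $b$.

We move inputs toward singular matrices without changing the answers. The resulting measure is dominated by a rotation-invariant one, under which kernels are rarely almost orthogonal to $b$. This shows that accuracy $e^{-Cd/\sqrt\kappa}$ costs $\Omega(d^2)$ queries. Restarting transfers that single bound to every other accuracy.

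Nearly singular random matrices were used for lower bounds in [11], and affine slices of a matrix ensemble in [7]. Section 7 uses nested perturbations, as does [7]. Our external tools are Weyl's integration formula, standard facts about Gaussian matrices (see [16]), and convexity of circular means of subharmonic functions.

## 2. Linear decision trees

Fix the random seed. An algorithm making $T$ linear measurements of a point $A$ in an $N$-dimensional Euclidean space is then a *tree of depth $T$*. The *cell* $\mathcal L(A)$ is the set of inputs that give the same answers as $A$. It is an affine subspace of dimension at least $N-T$. Let $E_m$ be the union of the cells of dimension $m$.

Orthonormalize the queries as they are made, omitting redundant ones. At the end, complete them to an orthonormal basis $e_1,\dots,e_N$ by a fixed Borel rule. Put $z_i=\langle e_i,A\rangle$. Each $e_i$ is a function of $z_1,\dots,z_{i-1}$, so $A\mapsto z$ is a norm-preserving Borel bijection. We call $z$ the *adaptive coordinates*.

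Suppose $A$ has a rotation-invariant law. Given $z_1,\dots,z_i$, its component orthogonal to $e_1,\dots,e_i$ is again rotation-invariant. By induction, $z$ has the same law as the coordinates of $A$ in a fixed basis. Thus $A\mapsto z$ preserves Gaussian measure. Since it preserves norms, it also preserves Lebesgue measure.

**Lemma 5.** Choose a center $A^\circ\in\mathcal L(A)$ that is Borel in $A$ and constant on cells. For $\rho>0$, the map $D_\rho A=A^\circ+\rho(A-A^\circ)$ preserves each cell and multiplies volumes in $E_m$ by $\rho^m$.

*Proof.* In adaptive coordinates, $E_m$ is a product $B_m\times\mathbb R^m$ whose fibers are isometric copies of the cells. Apply Fubini's theorem. ∎

## 3. The transport theorem

Let $\mathbb S^n$ be the real symmetric matrices with the Frobenius inner product. Put $N_n=n(n+1)/2$ and $\Omega_n=\{A\in\mathbb S^n:\|A\|\le1\}$. The matrix $\operatorname{clip}(Y)$ is obtained from $Y$ by projecting each eigenvalue onto $[-1,1]$.

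**Theorem 6.** For every tree of depth $T$ on $\mathbb S^n$ and every $a>1$, there is a Borel map $\Psi:\Omega_n\to\mathbb S^n$ such that:

1. $\operatorname{clip}(\Psi(A))\in\mathcal L(A)$.
2. $\|\Psi(A)-aA\|\le a-1$.
3. For every Borel $\phi\ge0$,
$$\int_{\Omega_n}\phi(\Psi(A))\,dA\le a^{T-N_n}\int_{\mathbb S^n}\phi(Y)\,dY.$$

We will expand each cell about a center. When a matrix hits the boundary of $\Omega_n$, we freeze its extreme eigenvector and continue in one dimension fewer.

Almost every $Y\in\mathbb S^n$ is uniquely $\sigma\ell\,vv^\top\oplus Y'$. Here $\sigma=\pm1$, $v$ is a unit vector up to sign, and $Y'$ acts on $v^\perp$ with $\|Y'\|<\ell$. By Weyl's formula, Lebesgue measure has Haar eigenvectors and eigenvalue density proportional to $V(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|$. Hence, for each sign,
$$dY=\gamma_n\det(\ell I-\sigma Y')\,d\ell\,dv\,dY',\tag{2}$$
where $dv$ is uniform and $\gamma_n$ is a constant.

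On $\partial\Omega_n$, write $Z=\sigma vv^\top\oplus B$ with $\|B\|<1$, and define
$$\beta(dZ)=\gamma_n\det(I-\sigma B)\,dv\,dB.$$
Give all other boundary points zero mass. In polar coordinates $Y=\ell Z$, formula (2) becomes $dY=\ell^{N_n-1}d\ell\,\beta(dZ)$.

For $A\in\operatorname{int}\Omega_n$, let $A^\circ$ be the point of least Frobenius norm in $\mathcal L(A)\cap\Omega_n$. Put
$$R(A)=\sup\{\rho:D_\rho A\in\Omega_n\}\in(1,\infty].$$
When $R(A)$ is finite, let $Z(A)=D_{R(A)}A$ be the exit point.

**Lemma 7.** The image under $(R,Z)$ of Lebesgue measure on $\{R<\infty\}$ is at most
$$2\rho^{T-N_n-1}\,d\rho\,\beta(dZ),\qquad\rho>1.$$

*Proof.* For $m\ge1$, let $\nu_m(S)$ be the volume of $\{A\in E_m\cap\operatorname{int}\Omega_n:Z(A)\in S\}$. The map $D_{1/\rho}$ takes this set onto its subset where $R>\rho$. By Lemma 5, the image measure is
$$\sum_m m\rho^{-m-1}\,d\rho\,\nu_m(dZ).$$
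Since $m\ge N_n-T$, it suffices to prove $\sum_m m\nu_m\le2\beta$.

Let $S$ be compact and $\delta>0$ small. If $Z(A)\in S$ and $R(A)\le1/(1-\delta)$, then $A=(1-t)Z+tA^\circ$ with $t\le\delta$. Thus $\|A-Z\|\le2\delta$. It follows that $\|A\|\ge1-2\delta$ and that $A/\|A\|$ lies in the closed $4\delta$-neighborhood $S^{4\delta}$ of $S$. The polar formula gives
$$\sum_m\big(1-(1-\delta)^m\big)\nu_m(S)\le2\delta\,\beta(S^{4\delta}).$$
Divide by $\delta$ and let $\delta\downarrow0$. Inner regularity extends the resulting inequality to all Borel sets. ∎

In particular, almost every exit point has exactly one eigenvalue of modulus one.

*Proof of Theorem 6.* We use induction on $n$, for all trees and all $a$. For $n=0$ the space is a point, and the assertion is $1\le a^T$.

Let $n\ge1$. On $\partial\Omega_n$, and on the null set of inputs with exceptional exit points, put $\Psi(A)=A$. This satisfies properties 1 and 2. Two cases remain.

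**Case $R\ge a$.** Put $\Psi(A)=D_aA=aA-(a-1)A^\circ$. This lies in $\Omega_n\cap\mathcal L(A)$, so properties 1 and 2 hold. By Lemma 5, this case contributes at most
$$a^{T-N_n}\int_{\|Y\|\le1}\phi(Y)\,dY\tag{3}$$
to the integral in property 3.

**Case $R=\rho<a$.** Write $Z=\sigma vv^\top\oplus B$, and set $a'=a/\rho$ and $\ell=2a'-1$. Running the tree on inputs $\sigma vv^\top\oplus(\cdot)$ defines a tree of depth $T$ in dimension $n-1$. Let $\Psi'$ be its map with parameter $a'$. Define
$$Y'=\Psi'(B),\qquad\Psi(A)=\sigma\ell\,vv^\top\oplus Y'.$$
The map $\Psi'$ depends only on $(\sigma,v,a')$. The recursion is finite and uses Borel operations, so it is jointly Borel in these parameters.

The matrix $\operatorname{clip}\Psi(A)=\sigma vv^\top\oplus\operatorname{clip}Y'$ gives the same answers as $Z$, and hence as $A$. This is property 1. Property 2 follows from
$$aA=a'Z+(a-a')A^\circ,\qquad\|\Psi(A)-a'Z\|\le a'-1.$$

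For property 3, the bound $\|Y'-a'B\|\le a'-1$ gives $\|Y'\|<\ell$ and
$$0\prec a'(I-\sigma B)\preceq\ell I-\sigma Y'.$$
Therefore $\det(I-\sigma B)\le(a')^{-(n-1)}\det(\ell I-\sigma Y')$.

Apply Lemma 7, then this determinant inequality, then the induction hypothesis in the variable $B$. The contribution of this case is at most
$$\int_1^a2\rho^{T-N_n-1}(a')^{-(n-1)}(a')^{T-N_{n-1}}\,\Phi(\ell)\,d\rho,$$
where
$$\Phi(\ell)=\gamma_n\sum_\sigma\int dv\int_{\|Y'\|<\ell}\phi(\sigma\ell vv^\top\oplus Y')\det(\ell I-\sigma Y')\,dY'.$$
Now $2\,d\rho/\rho=|d\ell|/a'$, $N_n=N_{n-1}+n$ and $\rho a'=a$. By (2), the bound equals
$$a^{T-N_n}\int_1^{2a-1}\Phi(\ell)\,d\ell=a^{T-N_n}\int_{1<\|Y\|<2a-1}\phi(Y)\,dY.$$
Adding (3) proves property 3. ∎

## 4. Volume estimates

Fix $d$ and put $N=N_d$. For $\ell=(\ell_1,\dots,\ell_j)$ with all $|\ell_i|\ge1$, and for $n+j\le d$, define
$$w_\ell(t)=\prod_i|\ell_i-t|,\qquad\mathcal Z_n(\ell)=\frac1{n!}\int_{[-1,1]^n}V(\lambda)\prod_kw_\ell(\lambda_k)\,d\lambda.$$
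Let $\mathbb E_\ell$ denote expectation under the normalized integrand. The next lemma uses the usual loop equations of random matrix theory.

**Lemma 8.** For $s>1$ and $\sigma=\pm1$,
$$\mathbb E_\ell\sum_k\frac1{s-\sigma\lambda_k}\le\sqrt{\frac{2N}{s^2-1}}.\tag{4}$$
For $n\ge1$,
$$\sum_{\sigma=\pm1}w_\ell(\sigma)\,\mathcal Z_{n-1}(\ell,\sigma)\le N\mathcal Z_n(\ell).\tag{5}$$

*Proof.* The integrand is Lipschitz, so we may integrate by parts. For (4), assume $\sigma=1$ by symmetry. In each coordinate use the vector field
$$\xi(t)=\frac{1-t^2}{s-t}=s+t-\frac{s^2-1}{s-t},$$
which vanishes at $\pm1$. With $g_k=1/(s-\lambda_k)$ we obtain
$$0=\mathbb E_\ell\Big[N_n-(s^2-1)\sum_{k\le l}g_kg_l+\sum_{k,i}\frac{\xi(\lambda_k)}{\lambda_k-\ell_i}\Big].$$
Each term in the last sum is nonpositive if $\ell_i\ge1$, and at most $1$ if $\ell_i\le-1$. Hence
$$\tfrac12(s^2-1)\,\mathbb E_\ell\Big(\sum_kg_k\Big)^2\le N_n+nj\le N,$$
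which gives (4).

For (5), use the vector field $\xi(t)=t$. The boundary term is the left side of (5). The interior term is
$$\mathcal Z_n(\ell)\,\mathbb E_\ell\Big[N_n+\sum_{k,i}\frac{\lambda_k}{\lambda_k-\ell_i}\Big]\le(N_n+nj)\,\mathcal Z_n(\ell).\qquad∎$$

**Lemma 9.** Let $\eta>0$. Let $\omega_j$ be the volume of the set of $Y\in\mathbb S^d$ with $\|Y\|\le\cosh\eta$ and exactly $j$ eigenvalues outside $[-1,1]$. Then $\omega_j\le e^{3d\eta j}\operatorname{vol}(\Omega_d)$.

*Proof.* By Weyl's formula, with $C_d$ independent of $j$,
$$\omega_j=C_d\int_{\cosh\eta\ge|\ell_1|>\dots>|\ell_j|>1}V(\ell)\,\mathcal Z_{d-j}(\ell)\,d\ell.$$
Let $j\ge1$ and write $\ell=(\ell',\sigma s)$. We move the last point from $\sigma s$ to $\sigma$.

The logarithmic derivative of $\mathcal Z_{d-j}(\ell',\sigma s)$ in $s$ is the left side of (4). Integrating and using $\sqrt{2N}\le d+1$ gives
$$\mathcal Z_{d-j}(\ell',\sigma s)\le e^{(d+1)\eta}\mathcal Z_{d-j}(\ell',\sigma).$$
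For $i<j$ we have $|\ell_i|>s$, so $|\ell_i-\sigma s|\le s|\ell_i-\sigma|$. Hence
$$V(\ell',\sigma s)\le e^{(d-1)\eta}\,V(\ell')\,w_{\ell'}(\sigma).$$
Integrate over $s$, sum over $\sigma$, and apply (5). This yields
$$\omega_j\le N(\cosh\eta-1)\,e^{2d\eta}\,\omega_{j-1}.$$
Finally, $N(\cosh\eta-1)\le d^2(\cosh\eta-1)\le\cosh(d\eta)\le e^{d\eta}$. ∎

## 5. Proof of Theorem 1

Write $\|x\|_H^2=x^\top Hx$. The *error* of $x$ for the system $(H,b)$ is
$$\|x-H^{-1}b\|_H^2=2(f(x)-f^*).$$

**Proposition 10.** Let $d\ge1000$ and $2\le\kappa\le d^2$, and put $h=1000d/\sqrt\kappa$. There is a random triple $(H_+,H_-,b)$ with
$$I\preceq H_\pm\preceq\kappa I,\qquad H_++H_-=(\kappa+1)I,\qquad\mathbb E\,b^\top H_\pm^{-1}b\le1,$$
and with the following property. An algorithm that is given $b$ and makes at most $d^2/5$ linear measurements of $H_+$ solves both systems to error $e^{-8h}$ with probability at most $2e^{-20h}$.

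*Proof.* Put $s=(\kappa+1)/(\kappa-1)$. Take $A$ uniform in $\Omega_d/s$ and, independently, $g\sim\mathcal N(0,I)$. For $\sigma=\pm1$ set
$$M_\sigma=I-\sigma A,\qquad H_\sigma=\frac{\kappa+1}2M_\sigma,\qquad b=\sqrt{\frac{\kappa+1}2}\,\frac gd.$$
The spectral bounds are immediate. By (4) with $j=0$,
$$\mathbb E\,b^\top H_\sigma^{-1}b=\frac{\mathbb E\operatorname{tr}M_\sigma^{-1}}{d^2}\le\frac{\sqrt{2N}}{d^2}\cdot\frac{\kappa+1}{2\sqrt\kappa}\le1.$$

After rescaling, success means finding $x_\pm$ whose residuals $r_\sigma=g-M_\sigma x_\sigma$ satisfy
$$r_\sigma^\top M_\sigma^{-1}r_\sigma\le d^2e^{-8h}.\tag{6}$$
Fix $g$ and the seed. Append $2d$ queries that measure $Ax_+$ and $Ax_-$. The resulting tree has depth at most $N/2$. Apply Theorem 6 with
$$\eta=h/d,\qquad a=\cosh^2(\eta/2).$$

Let $A$ be a successful input. Put $Y=\Psi(A)$ and $X=\operatorname{clip}Y$. By property 2, $\|Y\|\le2a-1=\cosh\eta$.

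Let $v$ be a unit eigenvector of $Y$ with eigenvalue $\sigma\ell$, where $\ell>1$. Then $(I-\sigma X)v=0$. Property 1 gives $Xx_\sigma=Ax_\sigma$, and therefore $v^\top g=v^\top r_\sigma$. Property 2 gives $a\sigma v^\top Av\ge2-a$, so
$$v^\top M_\sigma v\le2(a-1)/a\le\eta^2/2.$$
By Cauchy–Schwarz and (6),
$$|v^\top g|\le\eta d\,e^{-4h}\le\tfrac12e^{-3h}=:\tau.$$

Thus $\Psi$ maps successful inputs into the following set $S_g$. It consists of the matrices $Y$ with $\|Y\|\le\cosh\eta$ such that $|v^\top g|\le\tau$ for every unit eigenvector $v$ with eigenvalue outside $[-1,1]$.

A fixed $Y$ with $j$ such eigenvalues belongs to $S_g$ with probability at most $\tau^j$. Apply property 3 for each $g$, average over $g$, and use Lemma 9:
$$\Pr(\text{success})\le s^Na^{-N/2}\,\frac{\mathbb E\operatorname{vol}(S_g)}{\operatorname{vol}(\Omega_d)}\le s^Na^{-N/2}\sum_{j\ge0}(e^{3h}\tau)^j=2\Big(\frac s{\cosh(\eta/2)}\Big)^N.$$

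Put $u=\min\{\eta,\eta^2\}$, so $u\ge1000/\kappa$. Then $\ln\cosh(\eta/2)\ge u/12$ and $\ln s\le4/\kappa\le u/24$. Finally,
$$Nu/24\ge h\min\{d,h\}/48\ge20h.\qquad∎$$

We also need a simple baseline.

**Lemma 11.** Under the hypotheses of Theorem 1 or Theorem 2, $T\ge d/12$.

*Proof.* We may assume $T<d-1$. Take $u$ uniform on the sphere of radius $1/3$ in $\mathbb R^{d-1}$, and set
$$H=\frac32\begin{pmatrix}1&u^\top\\u&I\end{pmatrix},\qquad b=\tfrac43(1,0,\dots,0)^\top.$$
Then $I\preceq H\preceq2I$, the solution is $x^*=(1,-u)$, and the initial error is $4/3$. Success implies $|\hat x-x^*|^2\le4/75<1/18$.

Negating the unmeasured component of $u$ preserves its law and all answers. The algorithm can succeed on both inputs only if the measured component has squared length above $1/18$. By adaptive coordinates, this squared length has mean at most $T/(9(d-1))$. Markov's inequality gives $2/3\le1/2+T/(d-1)$. Hence $T\ge(d-1)/6$. ∎

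*Proof of Theorem 1.* Lemma 11 handles $d<1000$. We may also assume $\kappa\le d^2$, since the claimed bound is already of order $d^2$ at $\kappa=d^2$.

Take a $T$-query solver and a sample from Proposition 10. With probability at least $1/2$, both initial errors are at most $4$. Put $q=\lceil9h/\Lambda\rceil\le4h$.

For each system, start from $z=0$ and perform rounds $t=0,\dots,q-1$. In round $t$, call the solver with right-hand side $b-H_\sigma z$ and $2\Delta=4\varepsilon^t$. Add its output to $z$, and recompute the residual with $d$ measurements.

With probability at least $\frac12(2/3)^{2q}\ge\frac12e^{-4h}$, all promises hold and all calls succeed. Both final errors are then at most $4e^{-9h}\le e^{-8h}$. Proposition 10 forces $2q(T+d)>d^2/5$. Thus
$$T+d\ge c\min\{d^2,\ d\sqrt\kappa\,\Lambda\},$$
and Lemma 11 absorbs the additive $d$. ∎

## 6. Proof of Theorem 2

We place independent hard instances in dyadic groups of coordinates. Each instance is replaced as soon as the solver should have solved it.

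**Groups.** For each complete group $I_g=\{2^g,\dots,2^{g+1}-1\}\subseteq\{1,\dots,d\}$, put
$$n_g=2^g,\qquad\kappa_g=\min\{n_g^2,L_{2^{g+1}-1}\},\qquad U_g=n_g\min\{n_g,\Lambda\sqrt{\kappa_g}\}.$$
Comparing each index with the preceding group shows that the sum in Theorem 2 is at most $1+8\sum_gU_g$.

Discard the groups with $n_g<1000$, losing an additive constant. Those with $\kappa_g=n_g^2$ form an initial segment, and for them $U_g=4^g$. Keep only the last of these, losing a constant factor.

Put $h_g=1000n_g/\sqrt{\kappa_g}\ge1000$. From the second retained group onward, $h_g$ at least doubles at each step. Therefore $\sum_ge^{-h_g}\le1$. Set
$$q_g=\lceil13+36h_g/\Lambda\rceil,$$
so that $n_g^2/q_g\ge cU_g$.

**The process.** Maintain two block-diagonal systems, one for each sign, and an iterate $z$ for each. Unused coordinates carry the identity matrix and a zero right-hand side. In round $t=0,1,\dots$, do the following.

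1. For every $g$ such that $q_g$ divides $t$, replace block $g$ by a fresh sample from Proposition 10 with parameters $(n_g,\kappa_g)$. Multiply its right-hand side by $(e^{-h_g}\varepsilon^{t/4})^{1/2}$, and reset that block of both iterates to zero.
2. For each system, run the solver on $w\mapsto f(z+w)-f(z)$. Compute the gradient at the proposed point with $d$ queries; this also determines its value. Accept the point if the value has not increased.

All these systems are admissible. A round costs at most $2(T+d)$ partial derivatives.

**The errors decay.** Fix a sign. Let $e_t$ be the total error just before round $t$, with $e_0=0$. Step 1 adds error of mean at most $\varepsilon^{t/4}$.

Put $\theta=1/\Lambda<1$. Subadditivity and concavity of $x^\theta$ give
$$\mathbb E\,e_{t+1}^\theta\le\Big(\frac13+\frac2{3e}\Big)\big(\mathbb E\,e_t^\theta+e^{-t/4}\big).$$
Since $e^{1/4}(\frac13+\frac2{3e})<\frac34$, induction gives $\mathbb E\,e_t^\theta\le3e^{-t/4}$. By Markov's inequality, at any fixed time $t$ both total errors are at most $24^\Lambda\varepsilon^{t/4}$ with probability at least $3/4$.

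**Each sample is expensive.** Consider one sample in group $g$ at the end of its $q_g$ rounds, and undo its scaling. With probability at least $3/4$, both of its errors are at most
$$24^\Lambda\varepsilon^{q_g/4}e^{h_g}\le e^{-8h_g}.$$
All other samples are independent of it and can be simulated. Only queries with indices in $I_g$ measure its matrices. Apply Proposition 10 to the process truncated after $n_g^2/5$ such queries. It follows that, with probability at least $1/2$, more than $n_g^2/5$ of them occur during these rounds.

Run $Q$ rounds, where $Q$ is a common multiple of the $q_g$. Summing expected query counts gives
$$2Q(T+d)\ge\sum_g\frac Q{q_g}\cdot\frac{n_g^2}{10}\ge cQ\sum_gU_g.$$
Lemma 11 absorbs the additive terms. ∎

## 7. Proof of Theorem 3

Assume $d=2n$; a leftover coordinate can be given a known quadratic. Put
$$k=\min\{\kappa/10,\ (n/\ln n)^2\},\qquad h=1000n/\sqrt k\ge1000\ln n.$$
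Use the distribution of Proposition 10 with parameters $(n,k)$, conditioned on $|b|^2\le2k$. This event has probability at least $1/2$, so the success bound becomes $4e^{-20h}$.

**One level.** Fix a smooth radial cutoff $0\le\chi\le1$ that equals $1$ for $|y|\le1/2$ and $0$ for $|y|\ge1$. Its gradient and Hessian have norm at most an absolute constant $C_0\ge1$. Set
$$c_0=\frac1{12C_0},\qquad\theta=\frac{c_0}{8k^{3/2}},\qquad r_1=\frac{c_0}{\sqrt k},\qquad r_0=\theta e^{-4h},$$
$$H=H_+\oplus H_-,\qquad P=2H-I,\qquad w=\theta(b,b),\qquad y^*=H^{-1}w.$$
Then $I\preceq H\preceq P\preceq2kI$.

Define two convex $C^1$ functions on $[0,\infty)$:
$$\psi(t)=\begin{cases}t^2/2,&t\le r_1,\\r_1t-r_1^2/2,&t\ge r_1,\end{cases}\qquad\zeta(t)=\begin{cases}r_0^2/4+(t-r_0/2)_+^2,&t\le r_0,\\t^2/2,&t\ge r_0.\end{cases}$$
Put
$$\phi(y)=\chi(y)\big[\psi(\|y\|_P)-2w^\top y\big]+\zeta(\|y-y^*\|_P)-\tfrac12\|y-y^*\|_P^2.$$
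Call $\{y:\|y-y^*\|_P\le r_0\}$ the *core*. The last two terms of $\phi$ cancel outside the core. If $y$ is in the core, then $y/\theta$ solves both systems to error $e^{-8h}$.

The bracket is convex and $2c_0$-Lipschitz, vanishes at $0$, and has Hessian at most $P$. Derivatives of $\chi$ therefore contribute a Hessian term of norm at most $6C_0c_0=1/2$.

Since $\|y^*\|_P\le3\theta k$, the core lies where $\chi=1$ and $\|y\|_P<r_1$. On the core we thus have
$$\tfrac12|y|^2+\phi(y)=\text{const}+\tfrac12|y-y^*|^2+\zeta(\|y-y^*\|_P).$$

Consequently $\frac12|y|^2+\phi(y)$ is $C^{1,1}$, with Hessian between $\frac12I$ and $5kI$ almost everywhere. It equals $\frac12|y|^2$ outside the unit ball. It equals $\text{const}+\frac12|y-y^*|^2$ on the ball of radius $\varrho=r_0/(2\sqrt{2k})$ about $y^*$, and this ball lies in the core.

**Nesting.** Take $J$ independent levels. Put $z_1=0$ and $z_{j+1}=z_j+\varrho^{j-1}y_j^*$, and define
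$$f(x)=|x|^2+2\sum_{j=1}^J\varrho^{2(j-1)}\phi_j\Big(\frac{x-z_j}{\varrho^{j-1}}\Big).$$
Each new term is supported in a ball on which the preceding sum is an isotropic quadratic. So $f$ is $1$-strongly convex and $10k$-smooth, and the rescaled cores are nested.

The minimizer is $z_{J+1}$, and we may take $\Delta=5k$. If $10k\varepsilon\le\varrho^{2J}$, every $\varepsilon$-solution lies in all the cores.

**Counting queries.** Treat the output as one more query. Let $\tau_j$ be the time of the first query in core $j$, with $\tau_0=1$. Call level $j$ *fast* if $\tau_j<\infty$ and $\tau_j-\tau_{j-1}\le n^2/10$.

Answers before time $\tau_{j-1}$ do not depend on level $j$. A later query outside core $j$ can be answered from the earlier levels, the vector $b_j$, and two linear measurements $y^\top P_jy$ and $u^\top P_jy$, where $u$ is the query direction.

Simulate $\lfloor n^2/10\rfloor$ answers in this way from time $\tau_{j-1}$. Output one of the resulting $\lfloor n^2/10\rfloor+1$ query points at random. The simulation is exact until the core is entered, so
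$$\Pr(\text{level }j\text{ is fast})\le(n^2/10+1)\cdot4e^{-20h}\le1/8.$$
With probability at least $3/4$, at most half the levels are fast. This event intersects the success event, so $T\ge Jn^2/20$.

We have $\ln(10k)+\ln(1/\varrho)=O(h)$. If $\Lambda\ge Ch$, we can take $J\ge c\Lambda/h$, which gives $T\ge cd\sqrt k\,\Lambda$. If $\Lambda<Ch$, then $d\sqrt k\,\Lambda=O(d^2)$, and Theorem 1 gives the same bound. ∎

## 8. Proof of Theorem 4

We again show that cells contain nearly singular matrices. This time we use complex matrices and subharmonicity in place of transport.

Let $n=\lfloor d/2\rfloor$. A complex $n\times n$ matrix acts on $\mathbb R^{2n}$ with the same norm; pad with zeros if $d$ is odd. Every real measurement is the real part of a complex-linear one, and we reveal the latter.

Let $G$ have independent standard complex Gaussian entries, scaled to variance $1/n$. Fix
$$K=5000,\quad\delta=e^{-8-2\sqrt K},\quad\eta=\max\{4\varepsilon,1000/n\},\quad s=n\eta,\quad q=\lceil16Ks\rceil.$$
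The hypotheses let us assume that $n$ is large and $\eta$ is small; in particular, $K\eta^2\le\delta$. Let $B=(b_1,\dots,b_q)$ be an independent $n\times q$ standard complex Gaussian matrix.

**Lemma 12.** Suppose an algorithm is given $B$, makes at most $\delta n^2$ complex measurements of $G$, and outputs a matrix $X$ for which it has measured $GX$. Then the event
$$\mathcal E=\{\|GX-B\|_F^2+\eta^2\|X\|_F^2\le qs/4\}$$
has probability at most $2e^{-Ks^2}$.

*Proof.* Put $u(G)=\ln\det(G^*G+\eta^2I)$ and $W=\eta^2(GG^*+\eta^2I)^{-1}$. Direct differentiation gives
$$\partial_z\partial_{\bar z}\,u(G+zM)\big|_{z=0}=\operatorname{tr}\big[(G^*G+\eta^2I)^{-1}M^*WM\big]\ge0.\tag{7}$$
The sum of (7) over a complex orthonormal basis of matrices is $(\operatorname{tr}W)^2/\eta^2$.

Fix $B$ and the seed. Then $\mathcal E$ is a union of cells. Suppose its probability is at least $e^{-Ks^2}$.

By complex adaptive coordinates, $G=\bar G+G'$, where $\bar G$ is the projection onto the measured directions. Given the answers, $G'$ is Gaussian on the orthogonal complement, with variance $1/n$ per coordinate. Define
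$$\varphi(t)=\mathbb E\big[u(\bar G+e^{t/2}G')\mid\mathcal E\big].$$
Circular means of a subharmonic function are convex in the logarithm of the radius. The conditional law of $G'$ is phase-invariant, so (7) shows that $\varphi$ is convex. Gaussian integration by parts in the unmeasured directions gives
$$\varphi'(0)\le\frac{\mathbb E[(\operatorname{tr}W)^2\mid\mathcal E]}{n\eta^2}.\tag{8}$$

We next bound $\varphi$ at two points. The variable $|\det G|^2$ is a product of independent $\mathrm{Gamma}(j)/n$ variables, $1\le j\le n$. Since $\mathbb E\ln\mathrm{Gamma}(j)\ge\ln j-1$, we have $\mathbb Eu\ge-2n$.

Also, $u$ is $\sqrt n/\eta$-Lipschitz in the Frobenius norm. Gaussian concentration gives $\mathbb Ee^{t(u-\mathbb Eu)}\le e^{t^2/(4\eta^2)}$ for real $t$. Jensen's inequality on $\mathcal E$, optimized over $t<0$, yields
$$\varphi(0)\ge-(2+\sqrt K)\,n.$$

Adaptive coordinates give $\mathbb E\exp(n\|\bar G\|_F^2/2)\le2^{\delta n^2}$. By Jensen's inequality, $\mathbb E[\|\bar G\|_F^2\mid\mathcal E]\le4\delta n$. The AM–GM inequality and concavity of the logarithm then give
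$$\varphi(\ln\delta)\le n\ln(4\delta+\delta+\eta^2)\le n\ln(6\delta).$$

Convexity and the choice of $\delta$ now imply $\varphi'(0)\ge n/2$. By (8), $\mathbb E[(\operatorname{tr}W)^2\mid\mathcal E]\ge s^2/2$. Hence, for every $B$ and seed,
$$\Pr(\mathcal E)\le e^{-Ks^2}+\frac4{s^2}\,\mathbb E\big[(\operatorname{tr}W)^2\,\mathbf 1_{\mathcal E}\,\mathbf 1_{\{\operatorname{tr}W\ge s/2\}}\big].\tag{9}$$

The minimum of $\|GX-B\|_F^2+\eta^2\|X\|_F^2$ over $X$ is $\operatorname{tr}(B^*WB)$. So the last term of (9) is supported where $\operatorname{tr}(B^*WB)\le\frac q2\operatorname{tr}W$.

For fixed $G$ we have $0\preceq W\preceq I$, and therefore
$$\mathbb E_B\,e^{-\operatorname{tr}(B^*WB)/2}=\det(I+W/2)^{-q}\le e^{-3q\operatorname{tr}W/8}.$$
Thus $\operatorname{tr}(B^*WB)\le\frac q2\operatorname{tr}W$ has probability at most $e^{-q\operatorname{tr}W/8}$. After averaging over $B$ and the seed, the last term of (9) is at most
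$$\frac4{s^2}\sup_{t\ge s/2}t^2e^{-qt/8}=e^{-qs/16}\le e^{-Ks^2}.\qquad∎$$

*Proof of Theorem 4.* With no measurements and no conditioning, (8) is an equality and $\varphi'(0)\le n$. This holds for any regularization parameter, so for every $\mu>0$,
$$\mathbb E\operatorname{tr}(GG^*+\mu^2I)^{-1}\le n/\mu.\tag{10}$$

Take $\mu=64\eta\le1$. The matrix $S=GG^*$ has density proportional to $e^{-n\operatorname{tr}S}$ on the positive definite cone. Hence $S\succeq\mu^2I$ has probability $e^{-n^2\mu^2}=e^{-4096s^2}$. Conditionally on this event, $S-\mu^2I$ has the original law.

Use (10) and the standard fact that $\Pr(\|G\|\le3)\to1$. With probability at least $\frac12e^{-4096s^2}$, we then have
$$\|G\|\le4,\qquad\operatorname{tr}(GG^*)^{-1}\le4n/\mu.$$

Fix such a $G$ and put $R^2=8n/\mu$. Each $b_i$ satisfies $|G^{-1}b_i|\le R$ with probability at least $1/2$. Run a $T$-query solver on $(G/4,\,b_i/(4R))$ and multiply its output by $R$.

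Independently for each $i$, with probability at least $1/3$, this gives $|x_i|\le R$ and $|Gx_i-b_i|\le4R\varepsilon\le\eta R$. In that case
$$|Gx_i-b_i|^2+\eta^2|x_i|^2\le2\eta^2R^2=s/4.$$

Measure each $Gx_i$ as well. The resulting algorithm uses $q(T+n)$ measurements. Since $s\ge1000$, it achieves $\mathcal E$ with probability at least
$$\tfrac12e^{-4096s^2}\,3^{-q}>2e^{-Ks^2}.$$
Lemma 12 forces $q(T+n)>\delta n^2$, so $T+n\ge cn/\eta$. As $\eta$ is small, $T\ge cd\min\{d,1/\varepsilon\}$. ∎

## 9. What remains open

Theorem 3 does not determine the complexity of non-quadratic functions for $\kappa\gg(d/\ln d)^2$. Theorem 2 leaves a gap when a few coordinates dominate. We also do not treat the black-box Lipschitz model of [1]. Its Euclidean version with exact values was settled up to logarithmic factors in [9].

## References

1. Q. Deng, G. Lan, A. Rangarajan. Randomized block subgradient methods for convex nonsmooth and stochastic optimization. arXiv:1509.04609.
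2. Yu. Nesterov. Efficiency of coordinate descent methods on huge-scale optimization problems. *SIAM J. Optim.* 22, 2012.
3. Y. T. Lee, A. Sidford. Efficient accelerated coordinate descent methods and faster algorithms for solving linear systems. arXiv:1305.1922.
4. Z. Allen-Zhu, Z. Qu, P. Richtárik, Y. Yuan. Even faster accelerated coordinate descent using non-uniform sampling. arXiv:1512.09103.
5. Yu. Nesterov, S. Stich. Efficiency of the accelerated coordinate descent method on structured optimization problems. *SIAM J. Optim.* 27, 2017.
6. Yu. Nesterov, V. Spokoiny. Random gradient-free minimization of convex functions. *Found. Comput. Math.* 17, 2017.
7. Y. Dorn, D. Dvinskikh, T. Loginov, O. Osmanov, A. Shestakov, N. Tupitsa, A. Gasnikov. Lower bounds for gradient-free convex optimization and convex-concave saddle-point problems. arXiv:2610.00345.
8. W. Wu et al. Near-optimal exact-value zeroth-order complexity for smooth strongly convex optimization. arXiv:2609.18728.
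9. H. Zhang, C. Zhang, Z. Qi, Z. Lin. Near-optimal lower bounds for randomized algorithms in exact value zeroth-order convex optimization. arXiv:2607.16558.
10. A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.
11. M. Braverman, E. Hazan, M. Simchowitz, B. Woodworth. The gradient complexity of linear regression. arXiv:1911.02212.
12. M. Dereziński, E. Epperly, R. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842.
13. O. Shamir. A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874.
14. C. Chen, E. Epperly, M. Mahoney, R. Meyer, J. Urschel. A new angle on matrix-vector complexity. arXiv:2611.31955.
15. A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. *SIAM J. Optim.* 15, 2004.
16. G. Anderson, A. Guionnet, O. Zeitouni. *An Introduction to Random Matrices.* Cambridge University Press, 2010.
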